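\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\sW}{\mathsf W}
\newcommand{\sP}{\mathsf P}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sft}{\mathsf t}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\step}[1]{\smallskip\noindent\textsc{Step #1.}}

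\begin{document}

\title{Formation of Facets up to the Roughening Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a $2+1$ solid-on-solid interface of linear size $N$ between two
Bernoulli fields, conditioned on an excess of $AN^2$ particles. Ioffe and
Shlosman proved, for fixed $A$ and sufficiently low temperatures, that it
carries a stack of macroscopic monolayers whose number changes through first
order transitions. We prove this at every temperature below the roughening
temperature and for arbitrary bulk densities. The range is optimal: at and
above the roughening temperature the transitions disappear. We also let $A$
diverge at any rate $o(N)$. The number of monolayers then grows linearly in
$A$, and all of them converge to the Cheeger set of the box. The proof replaces
cluster expansions by a skeleton inequality for level lines which holds at all
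temperatures.
\end{abstract}

\maketitle

\section{Introduction}

A lattice facet of a three dimensional crystal is expected to exist exactly
below the roughening temperature, that is, as long as a step on it has positive
free energy. The microscopic descriptions of facets known to us treat steps by
cluster expansions, and so need very low temperatures. This is the case for the
solid-on-solid (SOS) model under a volume constraint \cite{BSS} or above a wall
\cite{CLMST,CHKS}, and for the discrete Gaussian model \cite{CL}.

It is also the case for the growth model of Ioffe and Shlosman \cite{IS08,IS},
where an SOS interface separates a dense and a dilute Bernoulli field, and the
system holds $AN^2$ more particles than it does on average. The main theorem of
\cite{IS} says that monolayers appear one at a time, at thresholds
$A_1<A_2<\dots$, and that between thresholds their boundaries converge to the
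solution of an isoperimetric problem. It assumes that the inverse temperature
$\beta$ is large, that the bulk densities obey a condition as $\beta\to\infty$,
and that $A$ is fixed. The chief difficulty is the interaction between level
lines which run side by side. It is controlled there by the polymer methods of
\cite{DKS,IST}.

Here we remove the three assumptions. The picture holds for every $\beta$ above
the roughening point $\beta_R$, and the transitions are absent for
$\beta\le\beta_R$. The excess may be any $A=o(N)$, so the number of interacting
level lines may diverge almost linearly in $N$. We find the limit shape of each
of them.

For the planar Ising model the Wulff construction is known in the whole
coexistence region, see \cite{ISc} and the references there. A basic tool is a
bound on the weight of contours through given points by a product of dual
two-point functions \cite{PV}. Our main technical result,
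Theorem~\ref{thm:skel}, is an SOS version of this bound. It shows that removing
a monolayer gains at least its step free energy, whatever the other layers do.
Conversely, inserting a monolayer costs at most its step free energy
(Proposition~\ref{prop:insert}). We therefore never estimate the interaction of
two level lines. The insertion bound uses convexity in the number of steps.
Related FKG arguments, giving the opposite bound, are in \cite{BEF,CMT}.

We rely on the duality between height functions and spin models, and on
Ginibre's inequality for the latter; see \cite{vEL}. Durand and Lammers
\cite{DL} used these tools to identify the step free energy of the height
function dual to the XY model. Lammers' sharpness theorem \cite{La} enters only
to identify $\beta_R$ with the point where the step free energy vanishes.

We do not decide which of the two competing stacks is chosen exactly at a
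threshold. Nor do we treat the $N^{1/3}$ fluctuations conjectured in \cite{IS}.
For the low temperature SOS model above a wall that scale was recently
established in \cite{CHKS}.

\section{The Model and the Results}

\subsection{The Model}
Let $\B=[-1,1]^2$, $B_N=\{-N+1,\dots,N-1\}^2$ and $q=e^{-\beta}$. The SOS
measure on functions $h:\Z^2\to\Z$ vanishing outside $B_N$, and the volume
under $h$, are
\[
\bP(h)\propto q^{\|\nabla h\|},\qquad
\|\nabla h\|=\sum_{x\sim y}|h_x-h_y|,\qquad V=\sum_xh_x .
\]
The model is \emph{localized} if $\sup_N\bE h_0^2<\infty$. The roughening
point $\beta_R$ is the infimum of such $\beta$. It is positive \cite{FS} and
finite \cite{BW}.

In the model of \cite{IS}, $N$ is even and $h$ has law
$\bP(\,\cdot\mid\max|h|\le N/2)$. It lies in a three dimensional box of $2M$
sites, $M=(2N+1)^2(N+2)/2$. Each of the $M+V$ sites below the interface holds a
particle with probability $p_s$, and each of the $M-V$ sites above it with
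probability $p_v$, independently. We only assume $0<p_v<p_s<1$. Let $\mathbb P$
be the joint law and $\Xi$ the number of particles. For $A\ge0$ put
\[
\mathcal X_A=\{\Xi\ge(p_s+p_v)M+AN^2\},\qquad
\mathbb P^A=\mathbb P(\,\cdot\mid\mathcal X_A),
\]
\[
\Delta=p_s-p_v,\qquad\delta=\frac A\Delta,\qquad
D=\frac{2\big(p_s(1-p_s)+p_v(1-p_v)\big)}{\Delta^2}.
\]

\subsection{Heuristics and statement of the main result}
Let $\tau$ be the step free energy, defined in Subsection~\ref{sub:tau}. It is
a seminorm with the symmetries of $\Z^2$, so it is either a norm or zero. Put
$\tau_1=\tau(1,0)$, and write $\tau(\sigma)$ for the $\tau$-length of a curve.
Let $\cU$ be the set of integer valued functions of bounded variation on $\R^2$
which vanish outside $\B$, and let $J(u)=\int\tau(\nabla u)$ be the total
$\tau$-length of the level lines of $u$.

A profile $u$ should cost $NJ(u)$. The rest of the excess has to come from a
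Gaussian fluctuation of the bulk. This leads to the problem
\begin{equation}\tag{VP$_\delta$}\label{VP}
\min_{u\in\cU}\cE_\delta(u),\qquad
\cE_\delta(u)=J(u)+I\Big(\delta-\int u\Big),\qquad I(t)=\frac{t_+^2}{2D}.
\end{equation}

Suppose that $\tau$ is a norm. The Wulff shape
$\sW=\{x:x\cdot n\le\tau(n)/\tau_1\ \forall n\}$ is inscribed in $\B$; let $w$
be its area. The Wulff plaquette of radius $r\in[0,1]$ is
$\sP_r=(1-r)\B+r\sW$. An \emph{optimal shape} of radius $r$ is either $\sP_r$
or a set $x+r\sW\subset\B$ with $r>0$. The latter is contained in $\sP_r$. A
\emph{stack} of $\ell$ layers is a function
\[
(\ell-1)\one_{\sP_r}+\one_{x+r\sW},\quad 0<r<1\quad\text{(type 1)},
\qquad\text{or}\qquad\ell\,\one_{\sP_r}\quad\text{(type 2)}.
\]
The empty stack counts as type 2. Finally set
\[
r_c=\frac2{2+\sqrt w},\qquad b_c=|\sP_{r_c}|=\frac{8\sqrt w}{2+\sqrt w},
\qquad\lambda_c=\frac{\tau_1}{r_c}.
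\]
The plaquette $\sP_{r_c}$ is the Cheeger set of $\B$: it minimizes
$\tau(\partial E)/|E|$, and the minimum is $\lambda_c$.

Contours of level $k$ are the loops separating $\{h\ge k\}$ from $\{h<k\}$; see
Subsection~\ref{sub:contours}. We write $d_H$ for the Hausdorff distance.

\begin{bigthm}\label{thm:A}
Let $\beta>\beta_R$ and $0<p_v<p_s<1$. Then $\tau$ is a norm, $w<4$, and the
following holds.

\noindent{\bf A1.} There are thresholds $0=A_0<A_1<A_2<\dots$, tending to
infinity, such that \eqref{VP} has a solution with $m$ layers if and only if
$A\in[A_m,A_{m+1}]$. All solutions are stacks. The solution with $m$ layers is
unique up to shifts of its top layer. At $A_m$, $m\ge1$, the two solutions have
different volumes.

\noindent{\bf A2.} Let $0\le A=A(N)=o(N)$. For a constant $C$, with
$\mathbb P^A$-probability tending to one, the contours of diameter larger than
$C\log N$ form a nested sequence $\Gamma_1,\dots,\Gamma_\ell$, $\ell\ge0$, in
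which $\Gamma_k$ is a positive contour of level $k$. Moreover
$|h-\sum_k\one_{{\rm int}\,\Gamma_k}|\le\log^4N$ everywhere.

\noindent{\bf A3.} Let $A(N)\to\Delta\delta<\infty$. Then
$-\frac1N\log\mathbb P(\mathcal X_A)\to\min\cE_\delta$. For every $\zeta>0$,
with $\mathbb P^A$-probability tending to one, \eqref{VP} has a solution $u$
with exactly $\ell$ layers such that
\[
\Big|\frac V{N^2}-\int u\Big|\le\zeta\qquad\text{and}\qquad
d_H\Big(\frac1N\Gamma_k,\partial\{u\ge k\}\Big)\le\zeta,\quad k=1,\dots,\ell.
\]

\noindent{\bf A4.} Let $A(N)\to\infty$, $A(N)=o(N)$. Then
$-\log\mathbb P(\mathcal X_A)\sim\lambda_c\delta N$ and, in
$\mathbb P^A$-probability,
\[
\frac\ell\delta\to\frac1{b_c}\qquad\text{and}\qquad
\max_{1\le k\le\ell}d_H\Big(\frac1N\Gamma_k,\partial\sP_{r_c}\Big)\to0 .
\]
\end{bigthm}

The range of $\beta$ cannot be enlarged. In the rough phase the interface
absorbs any excess, and there is no threshold.

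\begin{bigthm}\label{thm:B}
The step free energy is a norm if and only if $\beta>\beta_R$. If
$\beta\le\beta_R$, then for all fixed $A\ge0$ and $\zeta>0$,
\[
\frac1N\log\mathbb P(\mathcal X_A)\to0\qquad\text{and}\qquad
\mathbb P^A\big(V\ge(\delta-\zeta)N^2\big)\to1 .
\]
\end{bigthm}

\subsection{Structure of the paper}
Section~\ref{sec:var} solves \eqref{VP}. Section~\ref{sec:lines} states the
skeleton inequality and applies it to contours of all sizes.
Section~\ref{sec:proofs} constructs $\tau$ and proves Theorems~\ref{thm:A}
and~\ref{thm:B}. The skeleton inequality is proved in Section~\ref{sec:skel},
which uses from Section~\ref{sec:proofs} only the bound \eqref{eq:Gtau}.

\subsection{Some notation}
For a function $g$ on $\Z^2$ we let $g_N(x)$ be its value at the site nearest
to $Nx$. Thus $h_N\in\cU$ and $\int h_N=V/N^2$. Besides the $L^1$ norm we use
the weaker norm $\|u\|_\square=\sup_R|\int_Ru|$, over rectangles $R$ parallel
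to the axes. Diameters refer to the sup-norm. Constants $c,C>0$ may change from
line to line and do not depend on $N$.

\section{The variational problem}\label{sec:var}

In this section $\tau$ is any norm with the lattice symmetries and with
$\kappa:=4-w>0$. Dividing $\cE_\delta$ by $\tau_1$ only changes $D$, so we take
$\tau_1=1$. The results are essentially those of \cite{SS} and
\cite[Section~3]{IS}. We include proofs because we need general competitors in
$\cU$, and cannot exclude the case $4/\kappa\in\mathbb N$ which is set aside in
\cite{IS}.

\subsection{Optimal shapes and stacks}
The set $r\sW$ has area $wr^2$ and perimeter $2wr$. The plaquette $\sP_r$ has
area $4-\kappa r^2$ and perimeter $8-2\kappa r$. So an optimal shape of area
$b$ has perimeter
\[
\phi(b)=2\sqrt{wb}\quad(b\le w),\qquad
\phi(b)=8-2\sqrt{\kappa(4-b)}\quad(w\le b\le4).
\]
The function $\phi$ is strictly concave on $[0,w]$ and strictly convex on
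$[w,4]$, and $\phi'=1/r$. Its tangent at $b_c\in(w,4)$ passes through the
origin. Hence
\begin{equation}\label{eq:cheeger}
\phi(b_c)=\lambda_cb_c,\qquad\phi'(b_c)=\lambda_c,\qquad
\phi(b)>\lambda_cb\quad\text{for }b\ne0,b_c .
\end{equation}
Let $T(a)=\min\{J(u):u\in\cU,\ \int u\ge a\}$. The minimum is attained, since
sublevel sets of $J$ are compact in $L^1$.

\begin{lemma}\label{lem:iso}
For $a\ge0$, every minimizer for $T(a)$ is a stack with $\int u=a$. Moreover
$J(u)\ge\lambda_c\|u\|_1$ for all $u\in\cU$.
\end{lemma}

\begin{proof}
We first show that a convex $E\subset\B$ of area $b>0$ has
$\tau(\partial E)\ge\phi(b)$, with equality only for optimal shapes. Identify
convex sets with their support functions, and let
$\mathsf v(f,g)=\frac12\int_0^{2\pi}(fg-f'g')$ be the mixed area. Then
$\tau(\partial E)=2\mathsf v(E,\sW)$, and for $b\le w$ the claim is Minkowski's
inequality.

Let $b>w$. We have $\mathsf v(\B,\B)=\mathsf v(\B,\sW)=4$ and
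$s:=\mathsf v(E,\B)\le4$. By Fourier expansion $\mathsf v$ has one positive
direction, and its kernel consists of translations. So it is negative
semidefinite on the orthogonal complement of $\B$. The Cauchy--Schwarz
inequality for $E-\frac s4\B$ and $\sW-\B$ gives
\[
\mathsf v(E,\sW)\ge s-\sqrt{\kappa(s^2/4-b)} .
\]
The right side is strictly decreasing in $s$, because $b>ws^2/16$. At $s=4$ it
equals $\phi(b)/2$. Equality forces $s=4$ and $E-\B=r(\sW-\B)$ up to a
translation, that is, $E=\sP_r$.

Now let $u\in\cU$. Split the sets $\{u\ge k\}$, $k\ge1$, into indecomposable
components. Perimeters add up, and the outer boundary of each component is a
rectifiable Jordan curve \cite{ACMM}. The convex hulls $E_i$ of these curves
satisfy
\[
u\le\sum_i\one_{E_i},\qquad
\sum_i\phi(|E_i|)\le\sum_i\tau(\partial E_i)\le J(u).
\]
Applied to $|u|$, this and \eqref{eq:cheeger} give $J(u)\ge\lambda_c\|u\|_1$.

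Let $u$ be a minimizer. Sums of indicators of optimal shapes are competitors.
Hence $\sum|E_i|=a$, $u=\sum\one_{E_i}$, each $E_i$ is an optimal shape, and the
areas minimize $\sum\phi(|E_i|)$ given their sum. By strict concavity at most
one area is below $w$. Moving area from one set to another shows that all radii
are equal. So $u$ is a stack.
\end{proof}

\subsection{The sequence of transitions}
\begin{proposition}\label{prop:A1}
Statement {\bf A1} holds for every such norm and every $D>0$.
\end{proposition}

\begin{proof}
Solutions exist by compactness. By Lemma~\ref{lem:iso} they are stacks of
volume $a\le\delta$, so we may replace $I(t)$ by $t^2/2D$. Shrinking the top
layer of a nonempty solution gives
\begin{equation}\label{eq:first}
1/r\le(\delta-a)/D .
\end{equation}
The volume and the cost of a stack of type 1, respectively 2, are
\[
\big(4(\ell-1)+(4-\ell\kappa)r^2,\ 8(\ell-1)+2(4-\ell\kappa)r\big),\qquad
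\big(4\ell-\ell\kappa r^2,\ 8\ell-2\ell\kappa r\big).
\]
We may discard type 1 when $\ell\kappa\ge4$. Indeed, if $\ell\kappa>4$, the
type 2 stack with the same $\ell$ and $a$ is strictly cheaper, by
Cauchy--Schwarz. If $\ell\kappa=4$, volume and cost are those of
$(\ell-1)\one_\B$, which violates \eqref{eq:first}.

\step1 \emph{Uniqueness.} Up to shifts, the remaining stacks with $\ell$ layers
are parametrized by their volume. Their cost $T_\ell(a)$ satisfies
$T_\ell'=1/r$. The second derivative of $T_\ell(a)+(\delta-a)^2/2D$ is strictly
increasing on the open range $(4(\ell-1),\ell w)$ of type 1, and positive on
the range $[\ell w,4\ell]$ of type 2. So this $C^1$ function is strictly concave
on an initial open interval, possibly empty, and strictly convex afterwards. It
has at most one minimum point.

\step2 \emph{Order.} Take solutions for $\delta$ and $\delta'$ with $\ell<m$
layers and volumes $a$ and $a'$. We claim that $a<a'$. Adding the two
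optimality inequalities then gives $\delta\le\delta'$.

If $a'\le a$, both stacks are of type 2 and $mw\le a'\le a\le4\ell$. On
$[mw,4\ell]$ we have $T_\ell'>T_m'$. Since $T_\ell(a)\le T_m(a)$ and
$T_m(a')\le T_\ell(a')$, it follows that $a=a'$ and that both stacks solve
\eqref{VP}. Enlarging the second one gives
$T_m'(a)\ge(\delta-a)/D\ge T_\ell'(a)$, a contradiction.

\step3 \emph{No layer is skipped.} Suppose in addition that $\delta=\delta'$
and $m\ge\ell+2$. For type 2 the cost $\ell\phi(a/\ell)$ is jointly convex in
$(\ell,a)$. So if both stacks are of type 2, the point with first coordinate
$\ell+1$ on the segment from $(\ell,a)$ to $(m,a')$ is strictly better.

Otherwise $a<(m-1)w$. Indeed, if the first stack is of type 1, then $a<\ell w$.
If the second one is, then $m\kappa<4$ and $a\le4(m-2)<(m-1)w$. Hence the top
layer of the second stack has area less than $a'-a$. Moving it to the first
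stack strictly lowers the sum of the two energies, which is impossible.

\step4 Let $\mathcal D_\ell$ be the set of $\delta$ which admit a solution with
$\ell$ layers. By \eqref{eq:first} the areas of layers are bounded below,
locally uniformly in $\delta$. So the $\mathcal D_\ell$ form a locally finite
closed cover of $[0,\infty)$, and $\mathcal D_0\supset[0,D)$. Each
$\mathcal D_\ell$ is bounded, since adding $\one_\B$ pays when $\delta-a$ is
large. By Steps 2 and 3 they are consecutive nondegenerate intervals.
\end{proof}

\section{Level lines}\label{sec:lines}

\subsection{Bulk fluctuations}
Let $0\le\delta=o(N)$. For $|V|\le M$ let $W(V)$ be the probability of
$\mathcal X_A$ given the volume $V$. It is nondecreasing. The moderate deviation
principle for sums of independent Bernoulli variables and Hoeffding's
inequality give, for $V=(\delta-t)N^2$,
\begin{equation}\label{eq:MD}
\log W(V)=-NI(t)+o(N)\quad\text{uniformly for bounded }t,\qquad
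W(V)\le e^{-ct_+^2N}.
\end{equation}
Put $\lambda_0=2\beta+1$, $L=D\lambda_0+4$ and
$V_0=\lfloor(\delta-L)N^2\rfloor$. We claim that
\begin{equation}\label{eq:slope}
\log W(V+1)-\log W(V)\le C/N\qquad\text{for }V_0\le V<M .
\end{equation}
Let $X$ count the particles on all sites except the one which changes phase,
and let $n$ be the integer threshold in $\mathcal X_A$. Then
$W(V+1)-W(V)=\Delta\Pr(X=n-1)$ and $W(V)\ge p_v\Pr(X\ge n-1)$. So it suffices
to bound $\pi=\Pr(X=n-1\mid X\ge n-1)$. The law of $X$ is log-concave, so its
hazard rate is nondecreasing. Hence
$(1-\pi)^{N^2}\ge\Pr(X\ge n-1+N^2)\ge e^{-CN}$, the last bound by monotonicity
in $V$ and moderate deviations at $V_0$. This proves \eqref{eq:slope}.

Define $\psi_N(V/N^2)=\frac1N\log W(V)$ for $V_0\le V\le M$. Interpolate
linearly, and continue $\psi_N$ as a constant to the right and with slope
$\lambda_0$ to the left. Then $\psi_N\le0$ is nondecreasing and Lipschitz,
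uniformly in $N$. Also
\begin{equation}\label{eq:psi}
\sup_a|\psi_N(a)+\tilde I(\delta-a)|\to0,
\end{equation}
where $\tilde I=I$ on $(-\infty,L]$ and $\tilde I$ has slope $\lambda_0$ on
$[L,\infty)$. For $s\in\R$ set
\[
Y(s)=\bE\,e^{N\psi_N(s+V/N^2)},\qquad
\bQ_s=e^{N\psi_N(s+V/N^2)}\,\bP/Y(s),\qquad\bQ=\bQ_0 .
\]

\begin{lemma}\label{lem:bulk}
For fixed $s$ and large $N$,
\begin{equation}\label{eq:apriori}
Y(s)\ge e^{-C(1+\delta+|s|)N},\qquad
\bQ_s\big(s+V/N^2<\delta-L\big)\le e^{-3N}.
\end{equation}
If $\bQ(\max|h|\le N/2)\to1$, then $\bE[W(V);\max|h|\le N/2]\sim Y(0)$, and the
total variation distance between $\bQ$ and the law of $h$ under $\mathbb P^A$
tends to zero.
\end{lemma}

\begin{proof}
The map $h\mapsto h+\one_{B_N}$ raises $V/N^2$ by $4-o(1)$, and $\|\nabla h\|$ by
at most $8N$. Iterating it from the event $\{V\ge0\}$ gives the first bound. The
slope of $\tilde I$ is at least $\lambda_0$ on $[L-4,\infty)$. So on the event in
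\eqref{eq:apriori} the map multiplies $\bQ_s$-weights by at least
$e^{(4\lambda_0-8\beta-o(1))N}\ge e^{3N}$. This gives the second bound.

For $V<V_0$ we have $\log W(V)\le N\psi_N(V/N^2)+o(N)$, by \eqref{eq:MD}. Hence
$\{V<V_0\}$ is negligible for both weights. They coincide on
$\{V\ge V_0,\ \max|h|\le N/2\}$.
\end{proof}

More generally, call $\Psi:L^1(\B)\to\R$ a \emph{$\lambda$-tilt} if it is
$\lambda$-Lipschitz and bounded above, and put
\[
Y_\Psi(u)=\bE\,e^{N\Psi(u+h_N)},\qquad
\bP^\Psi=e^{N\Psi(h_N)}\,\bP/Y_\Psi(0).
\]

\subsection{Contours and their skeletons}\label{sub:contours}
Add one diagonal, always in the same direction, to each unit square of $\Z^2$.
The resulting triangular lattice $\T$ encodes the splitting rule of \cite{IS}.
For a triangle $\sfs$ let $\hat\sfs$ be the center of its square. A \emph{path}
is a sequence of distinct triangles in which consecutive ones share an edge; a
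\emph{loop} is a cyclic such sequence. We draw it on the dual lattice through
the points $\hat\sfs$. Its length $|\gamma|$ is the number of non-diagonal edges
it crosses. Let $\sL(\gamma)$ and $\sR(\gamma)$ be the sets of left and right
endpoints of all crossed edges. Both sets are $\T$-connected.

A \emph{contour of level $k$} is a loop with $h\ge k$ on $\sL(\gamma)$ and $h<k$
on $\sR(\gamma)$. It is \emph{positive} if $\sL(\gamma)$ lies inside it, and
\emph{negative} otherwise. Accordingly $\chi_\gamma=\pm\one_{{\rm int}\,\gamma}$.
Contours of one level share no triangles. Those around a given site are nested
with alternating signs, and the outermost is positive if and only if $k\ge1$.
Clusters of $\{h\ge k\}$ and $\{h<k\}$ are taken in $\T$. Each finite one has an
outer contour of level $k$, positive in the first case and negative in the
second.

Call a family of contours of one level \emph{simple} if $\sum\chi_\gamma$ takes
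only two values. A single contour is simple. So is the family of all contours of
level $k$ with diameter above a given number. For it the values are $0,1$ if
$k\ge1$, and $0,-1$ if $k\le0$.

Let $K\in\mathbb N$, and let $\gamma$ be a contour of diameter larger than $2K$.
Let $\sft_0$ be its first triangle in some fixed order. Let $\sft_{i+1}$ be the
first triangle after $\sft_i$ with $\|\hat\sft_{i+1}-\hat\sft_i\|_\infty=K$,
until we return to $\sft_n=\sft_0$. The \emph{$K$-skeleton} of $\gamma$ is
$S=(\sft_0,\dots,\sft_{n-1})$. Put $n(S)=n\ge2$ and
$\tau(S)=\sum\tau(\hat\sft_{i+1}-\hat\sft_i)$. Let $\chi_S\in\cU$ be the winding
number of the polygon with vertices $\hat\sft_i/N$. Then
\begin{equation}\label{eq:geom}
\begin{gathered}
\tau(S)\ge\tau_1Kn/2,\qquad{\rm diam}\,\gamma\le2Kn,\\
J(\chi_S)\le\tau(S)/N,\qquad\|\chi_S-(\chi_\gamma)_N\|_1\le CK^3n/N^2 .
\end{gathered}
\end{equation}
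For the last bound, an arc closed up by its chord has winding number $O(K)$,
supported in a square of side $2K$. Given $\sft_0$ and $n$ there are at most
$(16K)^n$ skeletons. For a set $\cS$ of skeletons, $n(\cS)$, $\tau(\cS)$ and
$\chi_\cS$ denote the sums over $\cS$.

\begin{theorem}[Skeleton inequality]\label{thm:skel}
For every $\beta>0$ there is $C_1$ with the following property. Let $\Psi$ be a
$\lambda$-tilt, $K\ge C_1$ and $\lambda K^3\le N$. Then for every level $k$ and
every nonempty set $\cS$ of $K$-skeletons,
\[
\bP^\Psi\big(\text{some simple family of level $k$ has skeletons }\cS\big)
\le(C_1K)^{n(\cS)}\,e^{-\tau(\cS)}\,\frac{Y_\Psi(\chi_\cS)}{Y_\Psi(0)} .
\]
\end{theorem}

In the rest of this section $\tau_1>0$ and $\Psi$ is a $\lambda$-tilt. All
bounds hold for large $N$, uniformly in $\Psi$, in the level $k$ and in the site
$x$. Put $\epsilon=\min(2,c_0/\lambda)$ with a small $c_0=c_0(\beta)$. A contour
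is \emph{large} if its diameter exceeds $\epsilon N$. A cluster is large if it
is infinite or its outer contour is large.

\subsection{Absence of intermediate contours}
\begin{lemma}\label{lem:inter}
The $\bP^\Psi$-probability that $x$ is surrounded by a contour of level $k$ with
diameter in $[R,\epsilon N]$ is at most $Ce^{-cR}$.
\end{lemma}

\begin{proof}
Fix $K\ge C_1$ with $16C_1K^2e^{-\tau_1K/4}\le e^{-1}$. We may assume $R>2K$.
For the skeleton $S$ of such a contour, $\chi_S$ is supported in a square of side
$\epsilon$, so $\|\chi_S\|_1\le C\epsilon J(\chi_S)$. If $c_0$ is small, then
\[
Y_\Psi(\chi_S)/Y_\Psi(0)\le e^{\lambda N\|\chi_S\|_1}\le e^{\tau(S)/2}.
\]
By Theorem~\ref{thm:skel} and \eqref{eq:geom} the probability is at most
$\sum_{n\ge R/2K}C(Kn)^2e^{-n}$.
\end{proof}

\subsection{Irrelevance of small contours}\label{sub:small}
We use a standard bond representation at height $k$; see \cite{Sh,La}. Given
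$h$, declare each edge $xy$ of $\Z^2$ \emph{open}, independently, with
probability $1-q^{|h_x-k|+|h_y-k|-|h_x-h_y|}$. An open edge has
$(h_x-k)(h_y-k)>0$. In the joint law a closed edge has weight
$q^{|h_x-k|}q^{|h_y-k|}$. Hence under $\bP$, given $|h-k|$ and the open edges,
the signs of $h-k$ on the open components contained in $B_N$ are independent and
uniform.

\begin{lemma}\label{lem:small}
{\rm(a)} For $j\ge1$, the $\bP^\Psi$-probability that $h_x\ge k+j$ while the
cluster of $x$ in $\{h>k\}$ is not large is at most $Ce^{-cj^{1/3}}$. The same
holds for $h_x\le k-j$ and $\{h<k\}$.

{\rm(b)} With $\bP^\Psi$-probability at least $1-N^{-4}$, no contour of level $k$
has diameter in $[C\log N,\epsilon N]$, and there is a function $v^k$ supported
in $B_N$ with $|v^k|\le\log^4N$, $\|v^k_N\|_\square\le N^{-1/4}$ and
\begin{align*}
h&\le k+v^k\quad\text{off the large clusters of }\{h>k\},\\
h&\ge k+v^k\quad\text{off the large clusters of }\{h<k\}.
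\end{align*}
\end{lemma}

\begin{proof}
(a) Let $R=\min(j^{1/3},\epsilon N)$. By Lemma~\ref{lem:inter} we may assume that
the outer contour of the cluster has diameter at most $R$. Let $g=h-k$ on the
cluster and $g=0$ elsewhere. Then $\|\nabla h\|=\|\nabla(h-g)\|+\|\nabla g\|$,
$\sum|g_y|\le R\|\nabla g\|$ and $\|\nabla g\|\ge j$. Since
$\lambda R/N\le c_0\le\beta/2$,
\[
\bP^\Psi(h)\le e^{-\beta j/4}\,e^{-\beta\|\nabla g\|/4}\,\bP^\Psi(h-g).
\]
The sum of $e^{-\beta\|\nabla g\|/4}$ over all $g$ supported within distance $R$
of $x$ is at most $e^{CR^2}$. This proves (a).

(b) By Lemma~\ref{lem:inter} and (a), outside an event of probability $N^{-5}$,
contours of levels $k$ and $k+1$ which are not large have diameter below
$C\log N$, and $|h-k|\le\log^4N$ on all clusters of $\{h>k\}$ and $\{h<k\}$
which are not large.

Let $v^k=h-k$ on those open components in $B_N$ which have diameter at most
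$\log^2N$ and on which $|h-k|\le\log^4N$. Let $v^k=0$ elsewhere. Then $v^k$
always equals $0$ or $h-k$, and it equals $h-k$ on the clusters which are not
large. This gives the two inequalities.

Condition on $|h-k|$, the open edges, and the signs on all other components. The
law of the remaining signs has density at most $e^{C\lambda N\log^4N}$ with
respect to the uniform law. Under the latter, by Hoeffding's inequality, the sum
of $v^k$ over a rectangle exceeds $N^{7/4}$ in modulus with probability at most
$2\exp(-cN^{3/2}/\log^{16}N)$. A union bound over the $O(N^4)$ rectangles
finishes the proof.
\end{proof}

\subsection{Large contours}
From now on skeletons of large contours are taken with
$K=\lfloor N^{1/4}\rfloor$. Let $\cS_k$ be the set of skeletons of all large
contours of level $k$.

\begin{lemma}\label{lem:large}
For every $\eta>0$, with $\bP^\Psi$-probability at least $1-N^{-4}$,
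\[
(1-\eta)\,\tau(\cS_k)\le\log\big(Y_\Psi(\chi_{\cS_k})/Y_\Psi(0)\big).
\]
\end{lemma}

\begin{proof}
Sum Theorem~\ref{thm:skel} over the sets $\cS$ which violate the inequality. The
result is at most $e^z-1$, where $z$ is the sum of
$(C_1K)^{n(S)}e^{-\eta\tau(S)}$ over skeletons of single large contours. By
\eqref{eq:geom},
$z\le CN^2\sum_{n\ge\epsilon N/2K}(16C_1K^2e^{-\eta\tau_1K/2})^n\le e^{-cN}$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Surface tension}\label{sub:tau}
Here and in Subsection~\ref{sub:lower}, $\beta>0$ is arbitrary. A \emph{flow} is
a finitely supported, antisymmetric, integer valued function $v$ on oriented
edges of $\Z^2$. Put $\|v\|=\sum_e|v_e|$, over unoriented edges. A dual path
$\gamma$ defines a flow $[\gamma]$: each crossing of an edge contributes $1$ in
the direction from right to left. For a finitely generated group $\cG$ of
finitely supported functions $\Z^2\to\Z$ set
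\[
Z_\cG(v)=\sum_{g\in\cG}q^{\|v+\nabla g\|},\qquad G_\cG(v)=Z_\cG(v)/Z_\cG(0).
\]
We write $G_\Lambda$ if $\cG$ consists of the functions supported in a finite set
$\Lambda$. For a finite connected subgraph $H$ of the dual lattice we write $G_H$
if $\cG$ consists of the functions whose gradient is supported on edges crossed
by $H$. Then $G_H(x,y):=G_H([\gamma])$ is the same for all paths $\gamma$ from
$x$ to $y$ in $H$.

\begin{lemma}\label{lem:gin}
{\rm(a)} $G_\cG(v+v')+G_\cG(v-v')\ge2G_\cG(v)G_\cG(v')$.

{\rm(b)} $G_\cG(v)\le1$, and $G_\cG(v)$ is nondecreasing in $\cG$ and in $q$.

{\rm(c)} $G_H(x,z)\ge G_H(x,y)G_H(y,z)$.

{\rm(d)} For every $\theta>0$ and large $N$, $\bP(\max|h|>\theta N)\le e^{-cN}$.
\end{lemma}

\begin{proof}
Let $p(\omega)=\sum_nq^{|n|}e^{in\omega}=(1-q^2)/(1-2q\cos\omega+q^2)$. Work on a
finite set of edges containing all supports. Let $\cG^\perp$ be the compact group
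of angle configurations $(\omega_e)$ with $\omega\cdot\nabla g\in2\pi\Z$ for all
$g\in\cG$. Fourier expansion gives
\begin{equation}\label{eq:dual}
Z_\cG(v)=\int_{\cG^\perp}\cos(v\cdot\omega)\prod_ep(\omega_e)\,d\omega,
\qquad\text{so}\qquad G_\cG(v)=\langle\cos(v\cdot\omega)\rangle .
\end{equation}
Since $\log p(\omega)={\rm const}+\sum_{m\ge1}\frac2mq^m\cos m\omega$, Ginibre's
inequality \cite{Gi} applies: real parts of characters are nonnegatively
correlated under $\langle\cdot\rangle$. This gives (a) and monotonicity in $q$.
For $\cG\subset\cG'$, sum (a) over $v'=\nabla g'$, where $g'$ runs through
representatives of $\cG'/\cG$. The result is $G_{\cG'}(v)\ge G_\cG(v)$. This
derivation follows \cite{RS}, where the weights are Gaussian.

For $G_H$ the $\omega_e$ are differences of angles $\varphi_x$ at the vertices of
$H$. So $G_H(x,y)=\langle\cos(\varphi_x-\varphi_y)\rangle$ in a nearest neighbor
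spin model. Fix $\varphi_y=0$. By Ginibre's inequality
$\langle\cos\varphi_x\cos\varphi_z\rangle\ge G_H(x,y)G_H(y,z)$. Given all
cosines, the signs of the sines form a ferromagnetic Ising model, because $p$
increases with $\cos\omega$. Hence
$\langle\sin\varphi_x\sin\varphi_z\rangle\ge0$, and (c) follows.

Part (d) is the argument of \cite{MS}. Write $h_x$ as a sum of at most $N$
gradients along a line. Inserting $e^{th_x}$ in \eqref{eq:dual} replaces
$p(\omega_e)$ by $p(\omega_e-it)$ on these edges. For $|t|\le\beta/2$ we have
$|p(\omega-it)|\le p(\omega)e^{Ct^2}$. So $\bE e^{th_x}\le e^{Ct^2N}$, which
implies (d).
\end{proof}

Let $G(y-x)=\sup_HG_H(x,y)$. This function has the lattice symmetries, is
supermultiplicative, and satisfies $G(x)\ge q^{\|x\|_1}$. The \emph{step free
energy} is
\[
\tau(x)=-\lim_{n\to\infty}\frac1n\log G(nx),\qquad x\in\Z^2 .
\]
It extends to a seminorm on $\R^2$ with
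$\tau_1\|x\|_\infty\le\tau(x)\le\tau_1\|x\|_1$ and $\tau_1\le\beta$. It is
nondecreasing in $\beta$. By (b), for every finite $\Lambda$ and every dual path
$\gamma$ from $x$ to $y$,
\begin{equation}\label{eq:Gtau}
G_\Lambda([\gamma])\le G(y-x)\le e^{-\tau(y-x)} .
\end{equation}

\begin{lemma}\label{lem:w}
If $\tau_1>0$, then $w<4$.
\end{lemma}

\begin{proof}
Suppose $w=4$, that is, $\tau=\tau_1\|\cdot\|_1$. Identify the dual lattice with
$\Z^2$, and let $\vartheta$ be the reflection in the line $x_1+x_2=0$. In a
centered square $H$, given the spins on this line, the two halves are independent
mirror copies. So the kernel $G(y-\vartheta x)$ is positive semidefinite on
$\{x_1+x_2\ge0\}$.

Put $d=(1,1)$, $z=(n,-n)$ and $\alpha=e^{-2\tau_1}<1$. Test the kernel on
combinations of $\one_{jd}\pm\one_{z+jd}$, $j\ge0$. This shows that the Hankel
matrices of $G(jd)\pm G(z+jd)$ are positive semidefinite. Both sequences are
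bounded by $2\alpha^j$, so they are moment sequences of positive measures on
$[-\alpha,\alpha]$, of masses $1\pm G(z)$. Hence
\[
\alpha^{-j}G(z+jd)=\int_{-1}^1s^j\,d\mu(s)
\]
for a signed measure $\mu$ of total variation at most one. By \eqref{eq:Gtau}
this moment is at most $\alpha^{n-j}$ for $j\le n$.

We use the identity $s^n=\mathrm E\,\mathsf T_{|X_n|}(s)$ of \cite{Ca}, where
$X_n$ is a simple random walk and $\mathsf T_j$ are the Chebyshev polynomials.
We have $|\mathsf T_j|\le1$ on $[-1,1]$, and the moduli of the coefficients of
$\mathsf T_j$ sum to at most $3^j$. Splitting at $|X_n|=\zeta n$ gives
\[
\alpha^{-n}G(2n,0)\le2e^{-\zeta^2n/2}+3^{\zeta n}\alpha^{(1-\zeta)n}.
\]
For small $\zeta$ this decays exponentially, contrary to the definition of
$\tau_1$.
\end{proof}

\subsection{Lower bounds: inserting layers}\label{sub:lower}
Let $E\subset\B$ be a convex body, and let $\rho$ be its gauge function about an
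interior point $o$, so that $E=\{\rho\le1\}$.

\begin{lemma}\label{lem:neck}
Let $0<s<t<1$ and $\eta>0$. Put $U=\{x\in\Z^2:s<\rho(x/N)<t\}$, and let $\chi$
be the indicator of its hole $\{\rho(x/N)\le s\}$. There is $\theta_1>0$ such
that, for large $N$ and all $1\le n\le\theta_1N$,
\[
G_U(n\nabla\chi)\ge e^{-nN(\tau(\partial E)+\eta)} .
\]
\end{lemma}

\begin{proof}
Choose a convex polygon $\Pi\subset\{s<\rho<t\}$ around the hole, with rational
vertices. By convexity $\tau(\Pi)\le\tau(\partial E)$. Fix $\eta'>0$. For each
side choose a lattice vector $z$ along it, and a box $H_z$, with
$G_{H_z}(0,z)\ge e^{-\tau(z)-\eta'|z|}$. By Lemma~\ref{lem:gin}(b,c) the tube
$H=\bigcup_{0\le i<m}(H_z+iz)$ satisfies
$G_H(0,mz)\ge e^{-m(\tau(z)+\eta'|z|)}$.

Take the $n$ polygons $No+(N+m_0j)(\Pi-o)$, $1\le j\le n$. Along each side of
each of them place such a tube, stopping at a large bounded distance from the
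corners. If the constant $m_0$ is large and $\theta_1$ is small, the tubes are
disjoint and their convex hulls lie in the annulus. Join consecutive tubes by
paths of bounded length. We obtain $n$ closed dual paths, each winding once
around the hole. Their total flow differs from $n\nabla\chi$ by the gradient of
a function supported in $U$.

By Lemma~\ref{lem:gin}(b) we may restrict to the sum of the groups of the tubes,
for which the partition function factorizes. The joints cost at most $q^{Cn}$.
Thus $G_U(n\nabla\chi)\ge q^{Cn}\prod_HG_H$, with $G_H$ taken between the ends
of $H$. It remains to take $\eta'$ and then $\theta_1$ small.
\end{proof}

\begin{proposition}\label{prop:insert}
Let $0<b<|E|$ and $\eta>0$. There is $\theta>0$ such that, for large $N$, all
integers $1\le j\le\theta N$ and all bounded nondecreasing $\Phi\ge0$,
\[
\bE\,\Phi(V-jbN^2)\ge e^{-jN(\tau(\partial E)+\eta)}\,
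\bE\big[\Phi(V);\ \|h_N\|_1\le\theta N\big].
\]
\end{proposition}

\begin{proof}
Fix $s<t<1$ with $s^2|E|>b$. Consider the annuli
$U_i=\{s+i/N<\rho(x/N)<t-i/N\}$, $0\le i\le(t-s)N/3$. A site lies on the exterior
boundary $\partial U_i$ for boundedly many $i$. So $\|h_N\|_1\le\theta N$ implies
one of the events $\mathcal B_i=\{\sum_{\partial U_i}|h_x|\le C\theta N^2\}$. Fix
$i$ with
\[
\bE[\Phi(V);\mathcal B_i]\ge N^{-1}\bE[\Phi(V);\|h_N\|_1\le\theta N].
\]
Let $U=U_i$, and let $\chi$ be the indicator of its hole, so $\sum\chi\ge bN^2$.
For a configuration $\xi$ off $U$ let $Z(\xi)$ be the partition function in $U$
with boundary condition $\xi$.

Apply Lemma~\ref{lem:neck} to the middle third of $U_0$, and put
$n=\lfloor\theta_1N\rfloor$. By Lemma~\ref{lem:gin}(b),
$Z(n\chi)/Z(0)\ge e^{-nN(\tau(\partial E)+\eta/3)}$. Adding $\xi\in\mathcal B_i$
to a boundary condition changes $\log Z$ by at most $C\theta N^2$. If $\theta$ is
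small compared with $\eta\theta_1$, then
\begin{equation}\label{eq:shift}
Z(\xi+j\chi)\ge e^{-jN(\tau(\partial E)+2\eta/3)}Z(\xi)
\end{equation}
for $j=n$.

The SOS weights are log-supermodular. By the four functions theorem \cite{AD},
$Z(\xi')Z(\xi'')\le Z(\xi'\vee\xi'')Z(\xi'\wedge\xi'')$. Take
$\xi'=\xi+(j+1)\chi$ and $\xi''=\xi+(j-1)\chi+1$. As $Z$ is invariant under
adding constants, this says that $j\mapsto\log Z(\xi+j\chi)$ is concave. So
\eqref{eq:shift} holds for all $j\le n$.

Replacing $\xi$ by $\xi+j\chi$ does not change the weight of edges off $U$. It
adds at least $jbN^2$ to the volume off $U$, and by FKG it stochastically
increases the volume in $U$. Summing over $\xi\in\mathcal B_i$ proves the claim.
\end{proof}

Take $\Phi=\one_{[0,\infty)}$ and use Lemma~\ref{lem:gin}(d). For the same $j$
and large $N$ we get
\begin{equation}\label{eq:lower}
\bP(V\ge jbN^2)\ge\tfrac13\,e^{-jN(\tau(\partial E)+\eta)} .
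\end{equation}

\subsection{Upper bounds: removing layers}
\begin{proposition}\label{prop:upper}
Let $\tau_1>0$, $\lambda>0$ and $\eta\in(0,1)$. There is $C_0$ such that, for
large $N$ and all $\lambda$-tilts $\Psi$,
\[
\bE\,e^{N\Psi(h_N)}\le4\exp\Big(N\sup_{u,v}\big\{\Psi(u+v)-(1-\eta)J(u)\big\}\Big),
\]
where $u\in\cU$, $\|v\|_1\le C_0$ and $\|v\|_\square\le N^{-1/4}$.
\end{proposition}

\begin{proof}
Choose $u\in\cU$ at which $e^{-(1-\eta)NJ(u)}Y_\Psi(u)$ is at least half of its
supremum, which is finite. Then
\[
Y_\Psi(0)\le2e^{-(1-\eta)NJ(u)}Y_\Psi(u),\qquad
Y_\Psi(u+\chi_\cS)\le2e^{(1-\eta)\tau(\cS)}Y_\Psi(u)\quad\text{for all }\cS .
\]
Apply Lemma~\ref{lem:large} with $\eta/2$ to the tilt $\Psi'=\Psi(u+\cdot)$. By
the second inequality, with $\bP^{\Psi'}$-probability tending to one there is no
large contour of level $0$ or $1$. Then $\{h>0\}$ and $\{h<0\}$ have no large
clusters. By Lemma~\ref{lem:small} and Markov's inequality, with
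$\bP^{\Psi'}$-probability at least $1/2$ we have $h=v^0$ and $\|h_N\|_1\le C_0$.
Hence $Y_\Psi(u)\le2\sup_ve^{N\Psi(u+v)}$.
\end{proof}

Take $\Psi(u)=(1-\eta)\lambda_c\min(\|u\|_1,a)$. By Lemmas~\ref{lem:w}
and~\ref{lem:iso}, for large $N$ and all $a$,
\begin{equation}\label{eq:tail}
\bP(\|h_N\|_1\ge a)\le4e^{-(1-\eta)\lambda_cN(a-C_0)} .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:B}}
We quote the following facts about the SOS model with zero boundary condition.
The field $|h|$ satisfies the FKG inequality, and the variance of $h_x$ increases
with the domain \cite{LO}. The set of localized $\beta$ is open, and for such
$\beta$ the limit $\lim_N\bE[{\rm sgn}\,h_0\,{\rm sgn}\,h_x]$ decays
exponentially in $|x|$ \cite{La}.

If $\tau_1>0$, apply Lemma~\ref{lem:small}(a) with $\Psi=0$ and $\lambda=0$. No
finite cluster is large, so the model is localized.

Suppose that $\tau_1=0$ and the model is localized. Let
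$X=\{0,\dots,n\}\times\{0\}$, $N\ge4n$ and $\Lambda=B_N\setminus X$. For $\xi$
supported in $X$, the probability that $h=\xi$ on $X$ is proportional to
$G_\Lambda(\nabla\xi)$. Fix a large $j$. Lemma~\ref{lem:neck} on scale $4n$ and
Lemma~\ref{lem:gin}(b) give $G_\Lambda(2j\nabla\one_X)\ge e^{-o(n)}$, uniformly
in $N$. Sum Lemma~\ref{lem:gin}(a), with $v=\nabla\xi$ and $v'=2j\nabla\one_X$,
over $|\xi|\le j$. Together with FKG for $|h|$ this gives
\[
\bP\big(\min_X|h|\ge j\big)\ge e^{-o(n)}\,\bP\big(\max_X|h|\le j\big)
\ge e^{-o(n)}(1-C/j^2)^{n+1}.
\]
Given $|h|$, the signs form an Ising ferromagnet with couplings
$\beta\min(|h_x|,|h_y|)$. By Griffiths' inequalities,
\[
\bE[{\rm sgn}\,h_0\,{\rm sgn}\,h_{(n,0)}]\ge
\tanh^n(\beta j)\,e^{-o(n)}(1-C/j^2)^{n+1}.
\]
As $j$ is arbitrary, this contradicts exponential decay.

So localization is equivalent to $\tau_1>0$. The set of such $\beta$ is open, and
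it is a half-line because $\tau_1$ is monotone. Hence it is $(\beta_R,\infty)$.

If $\tau_1=0$, then $\bP(V\ge\delta N^2,\ \max|h|\le N/2)\ge e^{-o(N)}$ by
\eqref{eq:lower} and Lemma~\ref{lem:gin}(d). The two limits in
Theorem~\ref{thm:B} now follow from \eqref{eq:MD}.\qed

\subsection{Proof of Theorem~\ref{thm:A}}
By Theorem~\ref{thm:B} and Lemma~\ref{lem:w}, $\tau$ is a norm with $w<4$. So
{\bf A1} is Proposition~\ref{prop:A1}. We prove the other statements for $\bQ$,
and transfer them to $\mathbb P^A$ in Step 3. The measures $\bQ_s$ come from
$\lambda$-tilts with a fixed $\lambda$. Below, $\phi$ and $T$ include the factor
$\tau_1$.

The functions $F_N(s)=\frac1N\log(Y(s)/Y(0))$ are nondecreasing and
$\lambda$-Lipschitz. It suffices to argue along subsequences, so we assume that
$F_N\to F$ locally uniformly.

\step1 \emph{Insertion.} By \eqref{eq:tail}, \eqref{eq:apriori} and
$\delta=o(N)$, we have $\bQ_s(\|h_N\|_1\le\theta N)\to1$ for all fixed $s$ and
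$\theta>0$. Apply Proposition~\ref{prop:insert} with $j=1$, an optimal shape $E$,
and $\Phi(V)=e^{N\psi_N(s+b+V/N^2)}$. Letting $b\uparrow|E|$ we get
$F(s+|E|)\le F(s)+\phi(|E|)$. Iterating over the layers of a minimizer for $T(a)$,
\begin{equation}\label{eq:FT}
F(s+a)-F(s)\le T(a)\qquad(s\in\R,\ a\ge0).
\end{equation}

\step2 \emph{One level.} Call $h$ \emph{good} if $\max|h|<N^3$ and the
conclusions of Lemmas~\ref{lem:small}(b) and~\ref{lem:large} hold for all
$|k|\le N^3$, with $\eta=\eta_N$. If $\eta_N\to0$ slowly enough, $h$ is good with
$\bQ$-probability tending to one.

Take any sequence of good configurations, and levels $k=k_N$ with
$\cS_k\neq\emptyset$. We claim that, along a subsequence, $k\ge1$, there is exactly
one large contour of level $k$, it is positive, and after rescaling it converges
in $d_H$ to the boundary of an optimal shape whose area $b>0$ satisfies
\begin{equation}\label{eq:Fb}
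F(b)=\phi(b).
\end{equation}

By Lemma~\ref{lem:large} and \eqref{eq:geom},
\[
(1-\eta_N)\,\tau(\cS_k)\le NF_N\Big(\int\chi_{\cS_k}\Big)
\le4\lambda N+CK^2\tau(\cS_k)/N .
\]
So the rescaled polygons have bounded total length, and their number is bounded.
Along a subsequence their number is constant, and they converge uniformly to
nonconstant closed Lipschitz curves $\sigma_i$. Also $\chi_{\cS_k}\to\chi$ in
$L^1$, where $\chi=\one_E$ if $k\ge1$ and $\chi=-\one_E$ if $k\le0$, for some set
$E$. Put $b=\int\chi$. By lower semicontinuity,
\[
0<\sum_i\tau(\sigma_i)\le F(b),\qquad J(\chi)\le F(b).
\]
Hence $b>0$ and $k\ge1$. By \eqref{eq:FT}, $F(b)\le T(b)\le J(\chi)$. So $\one_E$
is a minimizer for $T(b)$. By Lemma~\ref{lem:iso}, $E$ is an optimal shape, and
\eqref{eq:Fb} holds.

The function $\chi$ is locally constant off the curves, so they cover
$\partial E$. Their total length is at most $\tau(\partial E)$. Thus they lie in
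$\partial E$ and cover almost every point once. A nonconstant closed curve in
$\partial E$ which is not onto covers an arc twice. So there is one curve, and its
image is $\partial E$. A contour is within distance $K$ of its skeleton, and the
claim follows.

\step3 \emph{Proof of {\bf A2}.} By Step 2, for large $N$ a good configuration has
no large contour of level $k\le0$. At each level $k\ge1$ it has at most one,
$\Gamma_k$, which is positive. If $\Gamma_{k+1}$ exists, $k\ge1$, then
$\sL(\Gamma_{k+1})$ lies in a large cluster of $\{h\ge k\}$. So $\Gamma_k$ exists
and surrounds $\Gamma_{k+1}$. Let $\ell$ be the number of large contours. Put
$\Lambda_0=\Z^2$, $\Lambda_k={\rm int}\,\Gamma_k$ for $1\le k\le\ell$, and
$\Lambda_k=\emptyset$ for $k>\ell$.

There are no large negative contours, so $\Lambda_k$ meets no large cluster of
$\{h<k\}$. Every large cluster of $\{h>k\}$ lies in $\Lambda_{k+1}$. By
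Lemma~\ref{lem:small}(b), for $0\le k\le N^3$,
\begin{equation}\label{eq:sandwich}
h\ge k+v^k\quad\text{on }\Lambda_k,\qquad
h\le k+v^k\quad\text{off }\Lambda_{k+1}.
\end{equation}
This proves {\bf A2} for $\bQ$. By Step 2, $|\Lambda_\ell|\ge cN^2$. So
$\ell\le C\|h_N\|_1+\log^4N$, and by Step 1 we get $\bQ(\max|h|\le N/2)\to1$. By
Lemmas~\ref{lem:bulk} and~\ref{lem:gin}(d) we may replace $\mathbb P^A$ by $\bQ$,
and $\mathbb P(\mathcal X_A)$ by $Y(0)$, throughout.

\step4 \emph{Proof of {\bf A3}.} Here $\delta$ denotes the limiting value. Let
$\cE^*=\min\cE_\delta$, and let $\mathcal M$ be the set of solutions. Let
$\tilde\cE$ be $\cE_\delta$ with $\tilde I$ in place of $I$. If $\delta-\int u>L$,
adding $\one_\B$ lowers both functionals, since $8\tau_1<4\lambda_0$. So they have
the same minimum and the same minimizers. From $\bP(V\ge0)\ge1/2$, \eqref{eq:psi}
and \eqref{eq:FT} we get, for the volume $a$ of a solution,
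\begin{equation}\label{eq:Ylower}
\frac1N\log Y(0)=\frac1N\log Y(a)-F_N(a)\ge-\cE^*-o(1).
\end{equation}

Let $d(u)$ be the minimum of $\zeta$ and the $\|\cdot\|_\square$-distance from $u$
to $\mathcal M$. By compactness there is $t>0$ with
$\tilde\cE\ge\cE^*+t(d-\zeta/2)$ on $\cU$. Apply Proposition~\ref{prop:upper} to
$\psi_N(\int u)$ and to $\psi_N(\int u)+td(u)$. Only bounded $J(u)$ matter in the
supremum, so we may let $\eta\to0$. This gives
\[
Y(0)\le e^{-N\cE^*+o(N)},\qquad
Y(0)\,e^{Nt\zeta}\,\bQ\big(d(h_N)=\zeta\big)\le e^{-N\cE^*+Nt\zeta/2+o(N)} .
\]
With \eqref{eq:Ylower} we obtain the free energy, and we see that the
$\|\cdot\|_\square$-distance from $h_N$ to $\mathcal M$ tends to zero in
probability.

Take a sequence of good configurations for which this distance tends to zero.
Along a subsequence $\|h_N-u\|_\square\to0$ for some $u\in\mathcal M$. By Step 2 we
may also assume, for each fixed $k\ge1$, that either $\Gamma_k/N\to\partial E_k$
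with $E_k$ an optimal shape, or eventually $k>\ell$; then put $E_k=\emptyset$.
Integrating \eqref{eq:sandwich} over rectangles gives $u\ge k$ on $E_k$ and
$u\le k-1$ off $E_k$, almost everywhere. So $E_k=\{u\ge k\}$ for every $k\ge1$,
which proves {\bf A3}.

\step5 \emph{Proof of {\bf A4}.} Let $\delta\to\infty$, and fix $s$. By
\eqref{eq:apriori}, $V/N^2\to\infty$ in $\bQ_s$-probability. A good configuration
without large contours has $h=v^0$. So large contours exist, and Step 2 for
$\bQ_s$ yields an area $b>0$ with
\begin{equation}\label{eq:chain}
F(s+b)-F(s)=\phi(b).
\end{equation}
Such areas are bounded below, because $\phi(b)\le\lambda b$.

We claim that \eqref{eq:chain} with $b>0$ forces $b=b_c$. Put $b_1=b$. Given
$a_n=b_1+\dots+b_n$, choose $b_{n+1}$ satisfying \eqref{eq:chain} at $s+a_n$. Then
$a_n\to\infty$. Let $m=\lfloor a_n/b_c\rfloor$. By \eqref{eq:FT}, for large $n$,
\[
\sum_{i\le n}\phi(b_i)=F(s+a_n)-F(s)\le m\,\phi(a_n/m).
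\]
Subtract $\lambda_ca_n$ and use \eqref{eq:cheeger}. Since $a_n/m=b_c+O(1/m)$,
\[
0\le\phi(b)-\lambda_cb\le m\big(\phi(a_n/m)-\lambda_ca_n/m\big)\to0 .
\]
Hence $b=b_c$. In particular the area in \eqref{eq:Fb} is $b_c$. The levels $k_N$
in Step 2 were arbitrary, so $\max_kd_H(\Gamma_k/N,\partial\sP_{r_c})\to0$ on good
configurations.

Next, \eqref{eq:chain} at $s=-b_c$ and \eqref{eq:psi} give
\[
\bQ\big(V\ge(\delta+b_c)N^2\big)\le e^{o(N)}Y(-b_c)/Y(0)=e^{-N\phi(b_c)+o(N)}.
\]
With \eqref{eq:apriori}, $V/N^2=\delta+O(1)$ with probability tending to one. Cut
$\B$ into small squares. By \eqref{eq:sandwich}, for large $N$, $h=\ell+v^\ell$ on
the squares inside $\sP_{r_c}$, $h=v^0$ on those outside, and
$v^0\le h\le\ell+v^\ell$ on those meeting its boundary. So
$V/N^2=\ell(b_c+o(1))+o(1)$, and $\ell/\delta\to1/b_c$.

Finally, by \eqref{eq:psi} and \eqref{eq:apriori},
\[
e^{-o(N)}\,\bP(V\ge\delta N^2)\le Y(0)\le2\,\bP\big(V\ge(\delta-L)N^2\big).
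\]
Use \eqref{eq:tail} on the right. On the left use \eqref{eq:lower} with
$E=\sP_{r_c}$ and $j=\lceil\delta/b\rceil$, and let $b\uparrow b_c$. This gives
$-\log Y(0)\sim\lambda_c\delta N$.\qed

\section{The skeleton inequality}\label{sec:skel}

It remains to prove Theorem~\ref{thm:skel}. As in the Ising model \cite{PV}, we
sum over the arcs of the contours one at a time. The additional difficulty is that
an erased contour leaves one-sided constraints on the heights next to it, and
Ginibre's inequality does not apply under such constraints. We freeze those
heights, and use the bond representation to recover a constant boundary
condition.

For a path $\gamma$ of triangles we now define $[\gamma]$ on all edges of $\T$.
Norms still count only the edges of $\Z^2$. If $\gamma$ and $\gamma'$ have the same
ends, then $[\gamma]-[\gamma']$ sums to zero around every triangle. So it equals
$\nabla f_{\gamma,\gamma'}$ for a finitely supported integer function
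$f_{\gamma,\gamma'}$. For $m\in\Z$ put
\[
\cC_m(\gamma)=\{h\ge m\text{ on }\sL(\gamma),\ h\le m\text{ on }\sR(\gamma)\}.
\]

\subsection{Summation over one arc}
\begin{lemma}\label{lem:arc}
Let $\Psi$ be a $\lambda$-tilt, $\lambda K^3\le N$ and $K^{-2}\le\beta/4$. Let
$\sfs\ne\sft$ be triangles, and let $Q$ be the closed square of radius $K$ about
$\hat\sfs$. Let $\Sigma\subset\Z^2$ contain the vertices of $\sfs$ and all sites
outside $B_N\cap Q$. Let $\mathcal P$ be a set of paths from $\sfs$ to $\sft$, drawn
in $Q$, such that $f_{\gamma,\gamma'}=0$ on $\Sigma$ for all
$\gamma,\gamma'\in\mathcal P$. Then, with $C=C(\beta)$,
\[
\sum_{\gamma\in\mathcal P}q^{|\gamma|}\,
\bP^\Psi\big(\cC_m(\gamma)\bigm|h|_\Sigma\big)\le Ce^{-\tau(\hat\sft-\hat\sfs)} .
\]
\end{lemma}

\begin{proof}
\step1 Sample the bonds of Subsection~\ref{sub:small} at height $m$. Let
$\bar\Sigma$ consist of $\Sigma$ and all sites joined to it by open edges, and let
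$\Lambda=\Z^2\setminus\bar\Sigma$. Condition on $\bar\Sigma$, on the heights there,
and on the states of the edges with both ends there. It is enough to bound the
conditional sum.

Edges between $\Lambda$ and $\bar\Sigma$ are closed, so their weights factorize.
Hence $g=(h-m)\one_\Lambda$ has law proportional to $q^{\|\nabla g\|}e^{\psi(g)}$,
where $\psi$ comes from the tilt and $\psi(0)=0$. As $\sum|g_x|\le K\|\nabla g\|$,
\begin{equation}\label{eq:tilt}
|\psi(g)|\le\lambda K\|\nabla g\|/N\le K^{-2}\|\nabla g\| .
\end{equation}

If $\cC_m(\gamma)$ occurs, then $\gamma$ crosses no open edge, and
$g\in\cC_0(\gamma)$. Keep only the paths of $\mathcal P$ which cross no open edge
in $\bar\Sigma$, and fix one of them, $\gamma_0$. For any such $\gamma$ the function
$f_{\gamma,\gamma_0}$ vanishes on $\Sigma$ and is constant along those open edges.
So it is supported in $\Lambda$. To a pair $(\gamma,g)$ with $g\in\cC_0(\gamma)$
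assign $g^*=g+f_{\gamma,\gamma_0}$. It is supported in $\Lambda$, and
\begin{equation}\label{eq:add}
\|[\gamma_0]+\nabla g^*\|=\|[\gamma]+\nabla g\|=|\gamma|+\|\nabla g\| .
\end{equation}

\step2 The map $(\gamma,g)\mapsto g^*$ is injective. Suppose that $(\gamma,g)$ and
$(\gamma',g')$ have the same image. Then $g'-g=f:=f_{\gamma,\gamma'}$. Since $f=0$
at the vertices of $\sfs$, both paths leave $\sfs$ through the same edge.

Suppose that they agree until they enter a triangle $xyz\ne\sft$ through the edge
$xy$, with $x$ on the left, and that $f_x=f_y=0$. If they part there, we may assume
that $\gamma$ leaves through $yz$ and $\gamma'$ through $xz$. Then
$z\in\sL(\gamma)\cap\sR(\gamma')$, so $f_z=g'_z-g_z\le0$. But a path visits a
triangle only once, so $\gamma'$ does not cross $yz$, and $f_z=f_y+1=1$. This is a
contradiction. So the paths leave together, and $f_z=0$. By induction
$\gamma=\gamma'$, and then $g=g'$.

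\step3 Indicate the inverse temperature by a superscript. By \eqref{eq:tilt},
\eqref{eq:add} and Step 2, the conditional sum is at most
\[
Z_\Lambda^{\beta-K^{-2}}([\gamma_0])\big/Z_\Lambda^{\beta+K^{-2}}(0).
\]
Both partition functions involve $O(K^2)$ edges. So their logarithms are convex
functions of the inverse temperature, bounded in modulus by $CK^2$ on
$[\beta/2,2\beta]$. They are therefore $CK^2$-Lipschitz on $[3\beta/4,5\beta/4]$.
The ratio is thus at most $CG_\Lambda([\gamma_0])$, and \eqref{eq:Gtau} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:skel}}
Call a family of loops \emph{admissible} if it has skeletons $\cS$ and is a simple
family of level $k$ for some configuration. Let $\sL$ and $\sR$ be the unions of
its left and right sets. They are disjoint. Hence
\begin{equation}\label{eq:nocross}
\text{the family crosses no edge of $\T$ with both ends in $\sL$, in $\sR$, or in
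$\Z^2\setminus B_N$.}
\end{equation}

\step1 \emph{Erasing the contours.} Suppose that an admissible family $(\gamma_i)$
occurs in $h$, and let $\chi=\sum\chi_{\gamma_i}$. Then
$\|\nabla h\|=\|\nabla(h-\chi)\|+\sum|\gamma_i|$. The function $\chi$ takes its
larger value on $\sL$ and its smaller value on $\sR$. So
$h-\chi\in\bigcap_i\cC_m(\gamma_i)$, where $m=k-\max\chi\in\{k-1,k\}$.

Let $\Psi'=\Psi(\chi_\cS+\cdot)$ and $n=n(\cS)$. By \eqref{eq:geom} and
$\lambda K^3\le N$, we have $N\Psi(h_N)\le N\Psi'((h-\chi)_N)+Cn$. Thus the
probability in the theorem is at most
\begin{equation}\label{eq:peierls}
e^{Cn}\,\frac{Y_\Psi(\chi_\cS)}{Y_\Psi(0)}\sum_{m=k-1}^k\
\sum_{(\gamma_i)\text{ admissible}}q^{\sum|\gamma_i|}\,
\bP^{\Psi'}\Big(\bigcap_i\cC_m(\gamma_i)\Big).
\end{equation}

\step2 \emph{Summing over the arcs.} Fix $m$. Cut the loops at their skeleton
triangles. List the arcs as $\alpha_1,\dots,\alpha_n$, loop after loop, and in
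their natural order within each loop. Then
$\bigcap_i\cC_m(\gamma_i)=\bigcap_j\cC_m(\alpha_j)$.

Fix $\alpha_1,\dots,\alpha_{j-1}$, and let $\mathcal A$ be the set of arcs which
follow them in some admissible family. These arcs all go from the same $\sfs$ to
the same $\sft$, inside the square $Q$ of radius $K$ about $\hat\sfs$. Let $\Sigma$
consist of the sites outside $B_N\cap Q$, the vertices of $\sfs$, and the left and
right sets of $\alpha_1,\dots,\alpha_{j-1}$. The event
$\mathcal H=\bigcap_{i<j}\cC_m(\alpha_i)$ depends only on $h|_\Sigma$.

Let $\gamma,\gamma'\in\mathcal A$, and suppose that $f=f_{\gamma,\gamma'}$ vanishes
at the vertices of $\sfs$. We claim that $f=0$ on $\Sigma$. It vanishes outside $Q$.
By \eqref{eq:nocross} it is constant on each of the following $\T$-connected sets:
\begin{itemize}
\item the complement of $B_N$, which is unbounded;
\item the left or right set of a completed loop, which is not contained in $Q$
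because the loop has diameter larger than $2K$;
\item the left or right set of the part of the current loop already listed, which
contains a vertex of $\sfs$ unless it is empty.
\end{itemize}
In each case the constant is zero, and the claim follows.

Fix $\gamma_0\in\mathcal A$. Since $|\nabla f_{\gamma,\gamma_0}|\le2$, the
restriction of $f_{\gamma,\gamma_0}$ to the vertices of $\sfs$ takes at most $CK$
values as $\gamma$ varies. So $\mathcal A$ splits into at most $CK$ classes, and
Lemma~\ref{lem:arc} applies to each of them. Therefore
\[
\sum_{\alpha_j\in\mathcal A}q^{|\alpha_j|}\,
\bP^{\Psi'}\big(\mathcal H\cap\cC_m(\alpha_j)\big)
\le CK\,e^{-\tau(\hat\sft-\hat\sfs)}\,\bP^{\Psi'}(\mathcal H).
\]
Applying this for $j=n,n-1,\dots,1$ bounds the inner sum in \eqref{eq:peierls} by
$(CK)^ne^{-\tau(\cS)}$. This proves the theorem.\qed

\end{document}
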